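\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\WO}{\overset{\scriptscriptstyle0}{W}\,\!}

\begin{document}

\title[Bach-flat metrics of class $W^{2}_{2}$]
{Bach-flat and other critical metrics of class $W^{2}_{2}$ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly elliptic metrics of class $W^{2}_{2}$ on four-manifolds,
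which form the energy space of quadratic curvature functionals. We show that
every critical point of the Weyl functional in this space becomes smooth after
a change of coordinates and a conformal change. This was known for metrics of
class $W^{2}_{q}$ with $q>2$. Critical points of the other elliptic quadratic
functionals, such as $\int|\Rm|^{2}$, are shown to be real analytic in
suitable bi-Lipschitz coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth connected four-dimensional manifold without boundary.
We call a measurable Riemannian metric $g$ on $M$ \emph{admissible} if in every
chart the matrices $g=(g_{ij})$ and $g^{-1}=(g^{ij})$ are locally bounded and
$g\in W^{2}_{2,\loc}$. The curvature tensor $\Rm$, the Weyl tensor $W$, the
Ricci tensor $\Ric$, and the scalar curvature $R$ of such a metric are locally
square summable. Fix $\tau\in\bR$ and set
$$
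\cF_{\tau}(g)=\int\big(|\Ric|^{2}+\tau R^{2}\big)\,dV_{g}.
$$
An admissible $g$ is \emph{$\tau$-critical} if
\begin{equation}\label{critical}
\frac{d}{dt}\cF_{\tau}(g+tk)\Big|_{t=0}=0
\end{equation}
for every smooth symmetric tensor $k$ with compact support, the integration
being over the support of $k$.

The Gauss--Bonnet integrand $|\Rm|^{2}-4|\Ric|^{2}+R^{2}$ does not contribute
to variations. Modulo this integrand, every linear combination of
$\int|\Rm|^{2}$, $\int|\Ric|^{2}$, $\int R^{2}$ is a multiple of some
$\cF_{\tau}$ or of $\int R^{2}$. The last functional is not elliptic, since
all scalar-flat metrics minimize it. The functional $\int|\Rm|^{2}$
corresponds to $\tau=-1/4$. The conformally invariant Weyl functional
$\int|W|^{2}$ corresponds to $\tau=-1/3$, and its critical points are called
\emph{Bach-flat}.

The problem we address is whether critical points in the energy space are
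regular. Theorem \ref{main} answers it in the affirmative. If $g$ is
admissible and Bach-flat, then $e^{2f}g=\Phi^{*}\hat g$, where $\hat g$ is a
smooth Bach-flat metric, $f\in W^{2}_{2,\loc}$, and $\Phi$ is a locally
quasiconformal homeomorphism. If $g$ is $\tau$-critical with $\tau\ne-1/3$,
then $g=\Phi^{*}\hat g$, where $\hat g$ is real analytic and $\Phi$ is locally
bi-Lipschitz and of class $W^{3}_{2,\loc}$. No smallness, continuity, or gauge
condition is imposed on $g$.

D. DeTurck and J. Kazdan in \cite{DK} (1981) showed that metrics have their
best regularity in harmonic coordinates and that Einstein metrics are analytic
in them. T. Liimatainen and M. Salo in \cite{LS} (2016) found gauges in which
the Bach equation is elliptic and obtained regularity results in H\"older
classes.

G. Tian and J. Viaclovsky in \cite{TV1}, \cite{TV2} (2005) proved
$\varepsilon$-regularity and orbifold compactness theorems for Bach-flat
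metrics of constant scalar curvature under a bound on the Sobolev constant.
Isolated singularities of such metrics were also studied by J. Streets in
\cite{St} (2010). In these articles the metrics are assumed to be smooth away
from isolated points.

The result closest to ours is due to R. Avalos, A. Cogo, and A. Royo Abrego
\cite{ACR} (2026). They prove that Bach-flat four-manifolds of class
$W^{2}_{q}$, $q>2$, are smooth up to conformal diffeomorphisms. Such metrics
are H\"older continuous and the equation for them is subcritical. As far as we
know, the scale-invariant case $q=2$ has remained open. Its counterparts are
the regularity of $W^{1}_{2}$ Yang--Mills connections, which rests on
K. Uhlenbeck's gauge theorem \cite{Uh} (1982), and the regularity of weak
Willmore immersions proved by T. Rivi\`ere in \cite{Ri} (2008).

Our starting point is N.V. Krylov's article \cite{Kr} (2021) on the operators
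$a^{ij}D_{ij}+b^{i}D_{i}-c$ with $a\in VMO$, $b\in L_{d}$, $c\in L_{d/2}$. Its
basic idea is that, for $p<d/2$, the lower order terms are small perturbations
in $W^{2}_{p}$ once their bounded parts are removed. The tensor Laplacians of an
admissible metric have exactly such coefficients, with $d=4$, and the
curvature solves an adjoint equation. However, the curvature is only known to
be in $L_{2}$, which corresponds to the excluded value $p=d/2$. At this value
regularity fails for general equations (Remark \ref{counter}). Our main
observation is that the Bianchi identities restore it. They control the
divergence of the $L_{1}$-term in the equation, and this makes available an
inequality of J. Bourgain and H. Brezis \cite{BB} (2007) in the form given by
V. Maz'ya \cite{Ma} (2010). This is the content of Theorem \ref{endpoint}.

Once the curvature is in every $L_{p}$, we construct harmonic coordinates. For
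metrics of critical Sobolev class such coordinates were obtained, under
additional summability of the curvature, by D. Martino and T. Rivi\`ere in
\cite{MR} (2025). We have to allow an unbounded conformal factor, and we give
a proof based on \cite{Kr} and \cite{Uh}.

We write $D_{i}=\partial/\partial x^{i}$, $D_{ij}=D_{i}D_{j}$, and sum over
repeated indices. Open balls in $\bR^{4}$ are denoted by $B_{r}(x)$,
$B_{r}=B_{r}(0)$, the transpose of a matrix $A$ by $A^{*}$, and various
constants by $N$. The space $\WO^{2}_{p}(B_{1})$ consists of the functions in
$W^{2}_{p}(B_{1})$ with zero trace. For $p\in(1,\infty]$ we put
$$
L_{p-}=\bigcap_{1<s<p}L_{s,\loc},\qquad
W^{m}_{p-}=\bigcap_{1<s<p}W^{m}_{s,\loc}.
$$
By embedding theorems $W^{2}_{2-}\subset W^{1}_{4-}\subset L_{\infty-}$ and
$W^{2}_{4-}\subset W^{1}_{\infty-}$. All these spaces are algebras, and so is
$W^{2}_{2}\cap L_{\infty}$. If $f\in W^{2}_{2,\loc}$, then
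$e^{\pm f}\in W^{2}_{2-}$ by Trudinger's inequality.

\section{Adjoint systems in $L_{s}$ with $s>2$}

In this section and the next one the following assumption is in force.

\begin{assumption}\label{ass a}
The matrices $a(x)=(a^{ij}(x))$ are symmetric, their eigenvalues lie in
$[\delta,\delta^{-1}]$ for some $\delta\in(0,1)$, and
$a\in W^{1}_{4}(B_{1})$.
\end{assumption}

Extend $a$ to $\bR^{4}$ by $a(x)=a(x/|x|^{2})$. By Poincar\'e's inequality
$a\in VMO$, and its mean oscillation over any ball is at most
$N\|Da\|_{L_{4}(B_{1})}$. Thus Theorems 4.2 and 2.12 of \cite{Kr}, with $d=4$
and $c=0$, give the next lemma. For $b=0$ assertion (i) goes back to
\cite{CFL}.

\begin{lemma}\label{krylov}
Let $b^{i}\in L_{4}(B_{1})$ be real valued and $L=a^{ij}D_{ij}+b^{i}D_{i}$.

(i) For $1<p<4$ the operator $L:\WO^{2}_{p}(B_{1})\to L_{p}(B_{1})$ is an
isomorphism.

(ii) If $2<q<4$, $1<p<q$, $z\in W^{2}_{p,\loc}(B_{1})$, and
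$Lz\in L_{q,\loc}(B_{1})$, then $z\in W^{2}_{q,\loc}(B_{1})$ and
$$
\|z\|_{W^{2}_{q}(B_{1/4})}\leq N\big(\|Lz\|_{L_{q}(B_{1/2})}
+\|z\|_{L_{p}(B_{1/2})}\big).
$$

If $\|Da\|_{L_{4}(B_{1})}+\|b\|_{L_{4}(B_{1})}$ is small enough in terms of
$\delta,p,q$, then $N$ and the norm of $L^{-1}$ are bounded in terms of
$\delta,p,q$.
\end{lemma}

\begin{corollary}\label{weak}
If $b^{i}\in L_{4}(B_{1})$, $z\in W^{1}_{4-}(B_{1})$, and the distribution
$D_{j}(a^{ij}D_{i}z)+b^{i}D_{i}z$ belongs to $L_{4-}$, then
$z\in W^{2}_{4-}(B_{1})$.
\end{corollary}

Proof. For $\zeta\in C^{\infty}_{0}(B_{1})$ we have
$h:=D_{j}(a^{ij}D_{i}(\zeta z))\in L_{3/2}$. Lemma \ref{krylov} (i), with the
drift $D_{j}a^{ij}$, provides $w\in\WO^{2}_{3/2}(B_{1})$ such that
$D_{j}(a^{ij}D_{i}w)=h$. Both $w$ and $\zeta z$ are in $W^{1}_{2}(B_{1})$ and
have zero trace, so they coincide. Hence $z\in W^{2}_{3/2,\loc}$, and Lemma
\ref{krylov} (ii) applies. \qed

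We now pass to systems
\begin{equation}\label{system}
D_{ij}(a^{ij}u)=D_{ij}S^{ij}+D_{i}(b^{i}u)+cu
\end{equation}
for a vector-valued function $u$, understood in the sense of distributions in
$B_{1}$. Until the end of Section \ref{section endpoint} we also suppose the
following.

\begin{assumption}\label{ass bc}
The functions $b^{i}\in L_{4}(B_{1})$ and $c\in L_{2}(B_{1})$ are matrix
valued, and $S^{ij}=S^{ji}\in L_{\infty-}(B_{1})$ are vector valued.
\end{assumption}

The next theorem is the dual form of the perturbation argument of \cite{Kr}.

\begin{theorem}\label{adjoint}
Let $u\in L_{s,\loc}(B_{1})$ satisfy \eqref{system}, where either $s>2$, or
$s=2$ and $c=0$. Then $u\in L_{\infty-}(B_{1})$.
\end{theorem}

Proof. It is enough to show that $u\in L_{t,\loc}$ whenever $s<t<\infty$ and
$1/t\geq1/s-1/4$, since this step can be repeated. By translation and dilation
we need only do so near the origin. Let $q$ and $p$ be the exponents conjugate
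to $s$ and $t$, so that $1<p<q\leq2$. Put
$$
L\phi=a^{ij}D_{ij}\phi+b^{i*}D_{i}\phi-c^{*}\phi.
$$
By the H\"older and Sobolev inequalities, for $\kappa\in\{p,q\}$ and
$\rho\leq1$,
\begin{equation}\label{small}
\|b^{i*}D_{i}\phi-c^{*}\phi\|_{L_{\kappa}(B_{\rho})}\leq
N\big(\|b\|_{L_{4}(B_{\rho})}+\|c\|_{L_{2}(B_{\rho})}\big)
\|\phi\|_{W^{2}_{\kappa}(B_{1})}.
\end{equation}
Here we used that $\kappa<2$ unless $c=0$. Consequently, the identity
\begin{equation}\label{test}
\int u\cdot L\phi\,dx=\int S^{ij}\cdot D_{ij}\phi\,dx,
\end{equation}
which expresses \eqref{system}, extends to all compactly supported
$\phi\in W^{2}_{q}(B_{1})$.

Let $L_{\rho}$ be obtained from $L$ by setting $b$ and $c$ equal to zero
outside $B_{\rho}$. By \eqref{small} and Lemma \ref{krylov} (i) we can fix
$\rho\leq1/2$ so that
$L_{\rho}:\WO^{2}_{\kappa}(B_{1})\to L_{\kappa}(B_{1})$ is invertible for both
values of $\kappa$. Given $\psi\in C^{\infty}_{0}(B_{1})$, the solution
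$\phi\in\WO^{2}_{q}(B_{1})$ of $L_{\rho}\phi=\psi$ then satisfies
$\|\phi\|_{W^{2}_{p}}\leq N\|\psi\|_{L_{p}}$. For
$\zeta\in C^{\infty}_{0}(B_{\rho})$ we have $L(\zeta\phi)=\zeta\psi+h$, where
$$
h=2a^{ij}D_{i}\zeta D_{j}\phi+(a^{ij}D_{ij}\zeta+b^{i*}D_{i}\zeta)\phi.
$$
Since $1/p-1/4\leq1/q$ and $p<2$, embedding theorems give
$\|h\|_{L_{q}}\leq N\|\phi\|_{W^{2}_{p}}$. Substituting $\zeta\phi$ in
\eqref{test}, we obtain
$$
\Big|\int\zeta u\cdot\psi\,dx\Big|\leq
N\big(\|u\|_{L_{s}(B_{\rho})}+\|S\|_{L_{t}(B_{\rho})}\big)\|\psi\|_{L_{p}}
$$
with $N$ independent of $\psi$. Thus $\zeta u\in L_{t}$. \qed

\begin{remark}\label{counter}
The theorem is false for $s=2$ and general $c\in L_{2}$, as a well-known type
of example shows. Let $\ell=\ln(1/|x|)$. Near the origin
$u=|x|^{-2}\ell^{-1}$ is a distributional solution of $\Delta u=cu$ with
$c=2|x|^{-2}(\ell^{-2}-\ell^{-1})$. Both $u$ and $c$ are in $L_{2}$, but
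$u\notin L_{s}$ for any $s>2$.
\end{remark}

\section{Adjoint systems in $L_{2}$ with a condition on the divergence}
\label{section endpoint}

For $m=0,1,2,3$ set
$$
\|h\|_{-m}^{2}=(2\pi)^{-4}\int_{\bR^{4}}|\tilde h(\xi)|^{2}|\xi|^{-2m}\,d\xi,
$$
where $\tilde h$ is the Fourier transform of $h$. Then
$\|h\|_{0}=\|h\|_{L_{2}}$ and
\begin{equation}\label{negative}
\|D_{i}h\|_{-m-1}\leq\|h\|_{-m},\qquad\|h\|_{-1}\leq N\|h\|_{L_{4/3}},
\end{equation}
the second inequality being dual to Sobolev's. The following lemma is due to
Maz'ya \cite{Ma}; see also \cite{BB}. We include a short proof.

\begin{lemma}\label{BBM}
If $Q\in L_{1}(\bR^{4},\bR^{4})$ and $\|Q\|_{-2}<\infty$, then
$$
\|Q\|_{-2}^{2}\leq4\|\Div Q\|_{-3}^{2}+\|Q\|_{L_{1}}^{2}.
$$
\end{lemma}

Proof. Let $p_{t}(x)=(4\pi t)^{-2}e^{-|x|^{2}/(4t)}$. The function
$(|\xi|^{2}\delta^{ij}-4\xi^{i}\xi^{j})e^{-t|\xi|^{2}}$ is the Fourier
transform of
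$$
(4D_{ij}-\delta^{ij}\Delta)p_{t}(x)
=\frac{4x^{i}x^{j}-|x|^{2}\delta^{ij}}{4t^{2}}\,p_{t}(x).
$$
Write Parseval's identity for the quadratic form with this convolution kernel,
multiply it by $t^{2}/2$, and integrate over $t\in(0,\infty)$. Since
$$
\frac12\int_{0}^{\infty}t^{2}e^{-t|\xi|^{2}}\,dt=|\xi|^{-6},\qquad
\int_{0}^{\infty}p_{t}(x)\,dt=\frac{1}{4\pi^{2}|x|^{2}},
$$
all integrals converge absolutely, and we get
$$
\|Q\|_{-2}^{2}-4\|\Div Q\|_{-3}^{2}
=\iint K^{ij}(x-y)Q^{i}(x)Q^{j}(y)\,dxdy,
$$
where $K^{ij}(x)=(32\pi^{2})^{-1}(4x^{i}x^{j}|x|^{-2}-\delta^{ij})$. The
matrix $K(x)$ has norm less than one, and the assertion follows. \qed

In the next theorem $u=(u^{l}_{\alpha})$ is a finite family of vector fields,
labeled by $\alpha$, with components $l=1,\dots,4$, and
$(\Div u)_{\alpha}=D_{l}u^{l}_{\alpha}$.

\begin{theorem}\label{endpoint}
Let $u\in L_{2,\loc}(B_{1})$ satisfy \eqref{system} and
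\begin{equation}\label{constraint}
\Div u=b^{0}u
\end{equation}
with a matrix-valued $b^{0}\in L_{4}(B_{1})$. Then $u\in L_{\infty-}(B_{1})$.
\end{theorem}

Proof. By Theorem \ref{adjoint}, translations, and dilations, it suffices to
find $s>2$ such that $u\in L_{s}$ near the origin. Take $\rho\leq1/2$ so small
that
$$
\varepsilon:=\|Da\|_{L_{4}(B_{\rho})}
+\sum_{i=0}^{4}\|b^{i}\|_{L_{4}(B_{\rho})}+\|c\|_{L_{2}(B_{\rho})}\leq1.
$$
Let $B=B_{2r}(x_{0})\subset B_{\rho}$. Let $\zeta\in C^{\infty}_{0}(B)$ be
equal to one on $B_{r}(x_{0})$ and satisfy $0\leq\zeta\leq1$,
$r|D\zeta|+r^{2}|D^{2}\zeta|\leq N$. The constants $N$ in this proof do not
depend on $\rho,r,x_{0}$. Set $v=\zeta u$ and $T^{ij}=a^{ij}u-S^{ij}$. Then
in $\bR^{4}$
\begin{equation}\label{cut}
D_{ij}(a^{ij}v)=D_{ij}(\zeta S^{ij})+D_{i}V^{i}+Q,\qquad\Div v=V^{0},
\end{equation}
where $V^{0}=b^{0}v+u^{l}D_{l}\zeta$ and
$$
V^{i}=b^{i}v+2T^{ij}D_{j}\zeta,\qquad
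Q=cv-b^{i}uD_{i}\zeta-T^{ij}D_{ij}\zeta.
$$
Introduce
$$
\Lambda=\varepsilon\|v\|_{L_{2}}+r^{-1}\|u\|_{L_{4/3}(B)}+\|S\|_{L_{2}(B)}.
$$
H\"older's inequality yields
\begin{equation}\label{holder}
\sum_{i=0}^{4}\|V^{i}\|_{L_{4/3}}+\|\,|Da|\,|v|\,\|_{L_{4/3}}
+\|Q\|_{L_{1}}\leq N\Lambda.
\end{equation}

By \eqref{cut} and \eqref{negative} the quantity $\|Q\|_{-2}$ is finite. To
estimate it, take the divergence of the first equation in \eqref{cut}. By
mollifying $a$ one sees that
$\Div(a^{ij}v)=v^{l}D_{l}a^{ij}+a^{ij}V^{0}$. Therefore,
$$
\Div Q=D_{ij}\big(v^{l}D_{l}a^{ij}+a^{ij}V^{0}\big)
-\Div D_{ij}(\zeta S^{ij})-\Div D_{i}V^{i}.
$$
The first and third terms are second derivatives of $L_{4/3}$-functions, and
the second one consists of third derivatives of $L_{2}$-functions. So
\eqref{negative} and \eqref{holder} give $\|\Div Q\|_{-3}\leq N\Lambda$.
Lemma \ref{BBM}, applied for each $\alpha$, now shows that
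$\|Q\|_{-2}\leq N\Lambda$. Returning to \eqref{cut}, we conclude that
$$
\|D_{ij}(a^{ij}v)\|_{-2}\leq N\Lambda.
$$

By Lemma \ref{krylov} (i) there is $\phi\in\WO^{2}_{2}(B_{1})$ with
$a^{ij}D_{ij}\phi=v$ and $\|\phi\|_{W^{2}_{2}}\leq N\|v\|_{L_{2}}$. Fix
$\eta\in C^{\infty}_{0}(B_{1})$ equal to one on $B_{1/2}$. Then
$$
\|v\|_{L_{2}}^{2}=\int a^{ij}v\cdot D_{ij}(\eta\phi)\,dx
\leq\|D_{ij}(a^{ij}v)\|_{-2}\|\Delta(\eta\phi)\|_{L_{2}}
\leq N_{1}\Lambda\|v\|_{L_{2}}.
$$
Fix $\rho$ so that $N_{1}\varepsilon\leq1/2$ and absorb the first term of
$\Lambda$. Writing $(h)_{G}$ for the average of $h$ over $G$, we arrive at
$$
(|u|^{2})^{1/2}_{B_{r}(x_{0})}\leq
N(|u|^{4/3})^{3/4}_{B_{2r}(x_{0})}+N(|S|^{2})^{1/2}_{B_{2r}(x_{0})}
$$
whenever $B_{2r}(x_{0})\subset B_{\rho}$. By Gehring's lemma (Proposition 1.1
in Chapter V of \cite{Gi}), such a reverse H\"older inequality with
$S\in L_{\infty-}$ implies that $u\in L_{s,\loc}(B_{\rho})$ for some $s>2$.
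\qed

\section{Higher summability of the curvature}

In this section and the next one we work in a chart containing the closure of
$B_{1}$. We take an admissible $g$ and $f\in W^{2}_{2}(B_{1})$, and put
$$
\bar g=e^{2f}g.
$$
Curvatures, Christoffel symbols $\Gamma$, covariant derivatives, and $dV$
refer to $\bar g$ unless another metric is indicated. The symbol $g^{ij}$
always denotes the inverse of $g$.

By a \emph{term of weight $j$} we mean a finite sum of products, each
consisting of a smooth function of $g$ and of first and second derivatives of
$g$ and $f$ of total order $j$. For $j=1,\dots,4$ such a term belongs to
$L_{4/j}$. If $g$ and $f$ are replaced by their mollifications, it converges
in $L_{4/j,\loc}$, while terms of weight zero converge boundedly and almost
everywhere. This is how identities for smooth metrics are carried over below.
For instance, the Gauss--Bonnet and Pontryagin integrals have zero variation
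at every admissible metric. Notice that $\Gamma^{k}_{ij}$ has weight one and
that $R^{i}{}_{jkl}$ and $\Ric_{ij}$ have weight two.

Let $\cK$ be the set of symmetric tensors of class $W^{2}_{2}\cap L_{\infty}$
with compact support in $B_{1}$. Introduce
\begin{multline*}
I(\bar g,k)=\int\Big[-\langle\Ric,\Delta k\rangle
+(1+2\tau)R\,\nabla^{i}\nabla^{j}k_{ij}\\
-(2\tau+1/2)R\,\Delta\tr k+\langle P,k\rangle\Big]\,dV,
\end{multline*}
where all operations are those of $\bar g$ and
$$
P_{ij}=-2R_{ikjl}\Ric^{kl}-2\tau R\,\Ric_{ij}
+(1/2)(|\Ric|^{2}+\tau R^{2})\bar g_{ij}.
$$
For smooth data $I(\bar g,k)$ is the first variation of $\cF_{\tau}$ at
$\bar g$ in the direction $k$ (see Section 4.H of \cite{Be}). Since $\tr P=0$,
for scalar $\phi$ we have
\begin{equation}\label{trace}
I(\bar g,\phi\bar g)=-2(1+3\tau)\int R\,\Delta\phi\,dV.
\end{equation}

\begin{lemma}\label{variation}
For smooth $k\in\cK$ the left-hand side of \eqref{critical} equals $I(g,k)$.
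If $g$ is $\tau$-critical and either $f=0$ or $\tau=-1/3$, then
\begin{equation}\label{EL}
I(\bar g,e^{2f}k)=0\quad\forall k\in\cK.
\end{equation}
\end{lemma}

Proof. The integrand of $I(\bar g,e^{2f}k)$ with respect to $dx$ does not
change when a constant is added to $f$, so the exponentials cancel in it. It
has the form
\begin{equation}\label{form}
T_{2}D^{2}k+T_{3}Dk+T_{4}k,
\end{equation}
where $T_{j}$ is of weight $j$. Differentiation under the integral sign shows
that the left-hand side of \eqref{critical} has an integrand of the same form.
Mollifying $g$, we get the first assertion. If $\tau=-1/3$, the conformal
invariance of the Weyl functional gives $I(\bar g,e^{2f}k)=I(g,k)$ for smooth
$g,f,k$, and hence for our $g,f$ and smooth $k$. This proves \eqref{EL} for
smooth $k$. For $k\in\cK$ we mollify $k$ and use \eqref{form}, applying the
dominated convergence theorem to the last term. \qed

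\begin{lemma}\label{gauge}
Let $g$ be $\tau$-critical. If $\tau\ne-1/3$, then $R_{g}\in L_{\infty-}$.
If $\tau=-1/3$, then there is $f\in W^{2}_{2}(B_{1})$ such that $\bar g$ has
zero scalar curvature near the origin.
\end{lemma}

Proof. In the first case \eqref{trace} and \eqref{EL} with $f=0$ say that
$u=R_{g}\sqrt{\det g}\in L_{2}$ satisfies \eqref{system} with $a=g^{-1}$,
$S=0$, $c=0$, and $b$ of weight one. Theorem \ref{adjoint} applies.

In the second case write $\Delta_{g}=g^{ij}D_{ij}+\beta^{i}D_{i}$, where
$\beta\in L_{4}$, and recall that
$e^{2f}R=R_{g}-6\Delta_{g}f-6g^{ij}D_{i}fD_{j}f$. It suffices to solve
$$
g^{ij}D_{ij}f=(R_{g}/6-\beta^{i}D_{i}f)1_{B_{\rho}}-g^{ij}D_{i}fD_{j}f
$$
in $\WO^{2}_{2}(B_{1})$ for some $\rho>0$. Invert the operator on the left by
Lemma \ref{krylov} (i). We have $\|Df\|_{L_{4}}\leq N\|f\|_{W^{2}_{2}}$, and
$\|R_{g}\|_{L_{2}(B_{\rho})}+\|\beta\|_{L_{4}(B_{\rho})}\to0$ as
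$\rho\downarrow0$. So, for small $\rho$, the resulting map is a contraction of
a small closed ball of $\WO^{2}_{2}(B_{1})$ into itself. \qed

\begin{theorem}\label{curvature}
Let $g$ be $\tau$-critical. Take $f=0$ if $\tau\ne-1/3$, and take $f$ from
Lemma \ref{gauge} otherwise. Then $R^{i}{}_{jkl}\in L_{\infty-}$ in a
neighborhood of the origin.
\end{theorem}

Proof. By Lemma \ref{gauge}, $S_{0}:=g^{ij}\Ric_{ij}=e^{2f}R$ belongs to
$L_{\infty-}$ in some ball centered at the origin. We apply Theorem
\ref{endpoint} twice in this ball, with $a=g^{-1}$.

First let
$$
u^{l}_{m}=g^{lj}\Ric_{jm}-(1/2)S_{0}\delta^{l}_{m}.
$$
Since $u^{l}_{l}=-S_{0}$, the Ricci tensor is a linear function of $u$ with
coefficients of weight zero. For smooth data $e^{-2f}u$ is the Einstein tensor
of $\bar g$, and the contracted Bianchi identity reads $\Div u=b^{0}u$ with
$b^{0}$ of weight one. By mollification this remains true in our situation.

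Given $\phi=(\phi^{m}_{l})\in C^{\infty}_{0}$, substitute in \eqref{EL}
$$
k_{ij}=(1/2)(\det g)^{-1/2}(g_{im}\phi^{m}_{j}+g_{jm}\phi^{m}_{i})\in\cK.
$$
Every summand of the integrand contains a component of $\Ric$ as a factor. The
terms with $D^{2}\phi$ add up to $-u^{l}_{m}g^{ij}D_{ij}\phi^{m}_{l}$ plus
$S_{0}$ times a combination of second derivatives of $\phi$ with bounded
coefficients. The terms with $D\phi$ and with $\phi$ are linear in $u$, with
coefficients of weight one and two, respectively. Thus $u$ satisfies
\eqref{system} with $|S|\leq N|S_{0}|$, and Theorem \ref{endpoint} gives
$\Ric_{ij}\in L_{\infty-}$.

Next let $u$ be the family of vector fields with components
$$
u^{l}=\epsilon^{lmnk}R^{i}{}_{jnk},
$$
labeled by $(m,i,j)$, where $\epsilon$ is the alternating symbol. It determines
$R^{i}{}_{jnk}$ by a linear relation with constant coefficients. For smooth
data the second Bianchi identity says that $\Div u=b^{0}u$ with $b^{0}$ of
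weight one. It also implies the standard formula expressing $\Delta\Rm$ as a
linear combination of components of $\nabla^{2}\Ric$ and of contractions of
$\Rm\otimes\Rm$. Write this formula for $R^{i}{}_{jnk}$ and multiply it by
$e^{2f}$. The exponentials cancel, because the formula is invariant under
constant rescalings of the metric. Now move all derivatives which fall on the
curvature to the front of the corresponding products. We obtain \eqref{system}
with $b^{i}$ of weight one, $c$ of weight two, and $S$ linear in $\Ric_{ij}$
with coefficients of weight zero. Both equations survive mollification. Since
we already know that $S\in L_{\infty-}$, Theorem \ref{endpoint} yields
$u\in L_{\infty-}$. \qed

\section{Harmonic coordinates}

Here $g$ need not be critical. Instead we suppose the following.

\begin{assumption}\label{ass Rm}
The curvature $R^{i}{}_{jkl}$ of $\bar g=e^{2f}g$ belongs to $L_{\infty-}$
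near the origin.
\end{assumption}

We regard $\Gamma=(\Gamma^{k}_{ij}dx^{i})$ as a matrix-valued form. If
$\theta$ is a matrix with $\theta^{*}\theta=\bar g$, then the columns
$e_{1},\dots,e_{4}$ of $\theta^{-1}$ form an orthonormal frame. Its connection
form
$$
\omega=\omega_{i}dx^{i}=\theta\Gamma\theta^{-1}-(d\theta)\theta^{-1}
$$
takes values in skew-symmetric matrices.

\begin{lemma}\label{frame}
In a neighborhood of the origin there is an $SO(4)$-valued
$\sigma\in W^{2}_{2}$ such that the form $\omega$ corresponding to
$\theta=e^{f}\sigma g^{1/2}$ belongs to $W^{1}_{\infty-}$.
\end{lemma}

Proof. The connection form corresponding to $e^{f}g^{1/2}$ has weight one and
hence lies in $W^{1}_{2}$. By Theorem 1.3 of \cite{Uh}, a $W^{1}_{2}$
connection on a four-dimensional ball whose curvature is small in $L_{2}$ is
carried by some $SO(4)$-valued $\sigma\in W^{2}_{2}$ into a connection
$\omega\in W^{1}_{2}$ with $D_{i}\omega_{i}=0$. We use this on a small ball.
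The curvature
$$
\Omega_{ij}=D_{i}\omega_{j}-D_{j}\omega_{i}+[\omega_{i},\omega_{j}]
$$
is obtained from that of $\Gamma$ by conjugation with $\sigma g^{1/2}$, so it
is in $L_{\infty-}$. Furthermore,
\begin{equation}\label{coulomb}
D_{ii}\omega_{j}=D_{i}\Omega_{ij}-D_{i}[\omega_{i},\omega_{j}].
\end{equation}
Locally each $\Omega_{ij}$ is the divergence of an $L_{\infty-}$ vector field,
namely of the gradient of a Newtonian potential. Hence \eqref{coulomb} has the
form \eqref{system} with $c=0$ and $|b|\leq N|\omega|\in L_{4}$. By Theorem
\ref{adjoint}, $\omega\in L_{\infty-}$. Then \eqref{coulomb} and the
Calder\'on--Zygmund theorem give $\omega\in W^{1}_{\infty-}$. \qed

After a dilation we may assume that Assumption \ref{ass Rm} and Lemma
\ref{frame} hold in a neighborhood of the closure of $B_{1}$. Put
$\mu=e^{2f}\sqrt{\det g}$ and
$$
Lz=e^{2f}\Delta z=D_{j}(g^{ij}D_{i}z)+g^{ij}(D_{j}\ln\mu)D_{i}z.
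$$
This operator is covered by Lemma \ref{krylov}, with
$|b|\leq N(|Dg|+|Df|)$.

\begin{lemma}\label{bochner}
Let $y\in W^{2}_{4-}(B_{1})$ be real valued and $Ly=0$. Then the derivatives
$A_{m}=dy(e_{m})$ belong to $W^{2}_{4-}(B_{1})$ and
\begin{equation}\label{LA}
|LA|\leq N|\omega|\,|DA|+N\big(|D\omega|+|\omega|^{2}
+|\omega|(|Dg|+|Df|)+|\Ric|\big)|A|.
\end{equation}
Here the norms are Euclidean norms of components, and $N$ depends only on the
bounds for $g$ and $g^{-1}$.
\end{lemma}

Proof. For smooth data and compactly supported vector fields $X$, Bochner's
formula gives
$$
\int\big[\langle\nabla^{2}y,\nabla X\rangle-\Delta y\,\nabla_{i}X^{i}
+\Ric(\nabla y,X)\big]\,dV=0.
$$
By mollification this holds for our $\bar g$ and $y$ and for compactly
supported $X\in W^{1}_{4-}$. Notice that $A\in W^{1}_{4-}$. Taking
$X=\mu^{-1}\psi_{m}e_{m}$ with $\psi\in C^{\infty}_{0}$, we find
\begin{multline*}
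\int\big[g^{ij}(D_{i}A+\omega_{i}A)\cdot
(D_{j}\psi+\omega_{j}\psi-\psi D_{j}\ln\mu)\\
+\Ric(e^{f}e_{m},e^{f}e_{n})A_{m}\psi_{n}\big]\,dx=0.
\end{multline*}
The vectors $e^{f}e_{m}$ are bounded. After integrating by parts the term
$g^{ij}\omega_{i}A\cdot D_{j}\psi$, we see that the distribution $LA$ is a
function satisfying \eqref{LA}. The right-hand side of \eqref{LA} is in
$L_{4-}$, so Corollary \ref{weak} applies to each $A_{m}$. \qed

\begin{theorem}\label{coordinates}
There is a quasiconformal homeomorphism $y\in W^{2}_{4-}$ of a neighborhood of
the origin onto a domain in $\bR^{4}$ such that $Ly=0$ and $Dy=A\theta$, where
$A,A^{-1}\in W^{2}_{4-}$. In particular,
\begin{equation}\label{Dy}
Dy=e^{f}K,\qquad K,K^{-1}\in W^{2}_{2,\loc}\cap L_{\infty,\loc}.
\end{equation}
\end{theorem}

Proof. For $r\in(0,1)$ set
$$
g_{r}(x)=g(rx),\quad f_{r}(x)=f(rx)-(f)_{B_{r}},\quad
\sigma_{r}(x)=\sigma(rx),
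$$
and let $\theta_{r},\omega_{r},\Ric_{r},L_{r}$ be built from these data. The
metric $e^{2f_{r}}g_{r}$ is a constant multiple of the pull-back of $\bar g$ by
a dilation, so it is enough to prove the theorem for one such metric.

As $r\downarrow0$, the gradients of $g_{r},f_{r},\sigma_{r}$ tend to zero in
$L_{4}(B_{1})$. Also, for every $p<\infty$, $\omega_{r}(x)=r\omega(rx)$ tends
to zero in $W^{1}_{p}(B_{1})$, and $\Ric_{r}(x)=r^{2}\Ric(rx)$ tends to zero
in $L_{p}(B_{1})$. By the Poincar\'e and Trudinger inequalities, along a
sequence $r\downarrow0$ the matrices $\theta_{r}^{-1}$ converge in
$W^{1}_{p}(B_{1})$, $p<4$, to a constant matrix $A_{0}$ with $\det A_{0}>0$.

By Lemma \ref{krylov} (i) there is $y_{r}$ with $L_{r}y_{r}=0$ and
$y_{r}-x\in\WO^{2}_{p}(B_{1})$ for all $p<4$. Since $L_{r}x\to0$ in $L_{4}$,
we have $y_{r}\to x$ in these spaces, and hence uniformly. Therefore
$A_{r}:=(Dy_{r})\theta_{r}^{-1}\to A_{0}$ in $W^{1}_{p}(B_{1})$, $p<4$. By
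Lemma \ref{bochner}, $A_{r}\in W^{2}_{4-}$ and $L_{r}A_{r}\to0$ in
$L_{3}(B_{1})$. Lemma \ref{krylov} (ii), applied to $A_{r}-A_{0}$, shows that
$A_{r}\to A_{0}$ in $W^{2}_{3}(B_{1/4})$, and hence uniformly in $B_{1/4}$.

Fix $r$ for which $|y_{r}-x|\leq1/16$ and $\inf_{B_{1/4}}\det A_{r}>0$, and
drop the index $r$. From $Dy=e^{f}A\sigma g^{1/2}$ we get
$|Dy|^{4}\leq N\det Dy$, that is, $y$ is quasiregular in $B_{1/4}$. By
Reshetnyak's theorem (see Chapter I of \cite{Rc}) a nonconstant quasiregular
map is open and discrete and has positive local index at every point. The
degree of $y|_{B_{1/4}}$ at any point of $B_{3/16}$ equals one, so each such
point has exactly one preimage in $B_{1/4}$. As $y(B_{1/8})\subset B_{3/16}$,
the map $y$ is injective on $B_{1/8}$. \qed

Let $z=y^{-1}$. It is also quasiconformal, and the change of variables formula
holds for $y$ and $z$ (see \cite{Rc}). Since $Dy$ and $(Dy)^{-1}$ are in
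$L_{\infty-}$, the same is true of $Dz$ and $(Dz)^{-1}$. By H\"older's
inequality and approximation, composition with $y$ or $z$ therefore preserves
the classes $L_{p-}$ and $W^{1}_{p-}$, and the chain rule is valid. In
particular, weak harmonicity of a $W^{1}_{4-}$-function does not depend on
which of the two coordinate systems is used. In the coordinates $y$ the metric
$\bar g$ becomes
$$
\hat g=(AA^{*})^{-1}\circ z\in W^{1}_{\infty-},
$$
which is continuous and positive definite.

\begin{lemma}\label{transfer}
We have $\hat g\in W^{2}_{\infty-}$, the coordinates are harmonic for
$\hat g$, and the curvature of $\bar g$ is the pull-back of the curvature of
$\hat g$. If \eqref{EL} holds, then $\hat g$ is $\tau$-critical.
\end{lemma}

Proof. Harmonicity follows from $Ly=0$. Let $\hat\Gamma\in L_{\infty-}$ be the
Christoffel form of $\hat g$ and let $J=Dy\in W^{2}_{2-}$. Differentiating
$\bar g=J^{*}(\hat g\circ y)J$, we obtain the usual law
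\begin{equation}\label{law}
\gamma:=y^{*}\hat\Gamma=J\Gamma J^{-1}-(dJ)J^{-1}.
\end{equation}
It follows that
$$
d\gamma+\gamma\wedge\gamma=J(d\Gamma+\Gamma\wedge\Gamma)J^{-1}.
$$
Thus $\gamma$ and $d\gamma$ are both in $L_{\infty-}$. The equality
$d(z^{*}\gamma)=z^{*}d\gamma$ holds for the mollifications of $\gamma$, and
hence for $\gamma$. Since $z^{*}\gamma=\hat\Gamma$, the distributional
curvature $d\hat\Gamma+\hat\Gamma\wedge\hat\Gamma$ is the curvature of $\bar g$
transformed as a tensor. In particular, it is in $L_{\infty-}$.

In harmonic coordinates (see \cite{DK})
\begin{equation}\label{ricci}
D_{k}(\hat g^{kl}D_{l}\hat g_{ij})=-2\widehat{\Ric}_{ij}
+H_{ij}(\hat g,D\hat g),
\end{equation}
where $H$ is quadratic in $D\hat g$ and analytic in $\hat g$. For our $\hat g$
this holds in the sense of distributions. Indeed, one can pass to the limit in
the formula for general coordinates, whose additional terms are derivatives of
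$\hat g_{im}\hat g^{kl}\hat\Gamma^{m}_{kl}=0$. The right-hand side of
\eqref{ricci} is in $L_{\infty-}$ and the coefficients are in
$W^{1}_{\infty-}$. The classical $L_{p}$-theory gives
$\hat g\in W^{2}_{\infty-}$.

Finally, let $\hat k$ be smooth, symmetric, and compactly supported. By
\eqref{Dy},
$$
y^{*}\hat k=e^{2f}k,\qquad k=K^{*}(\hat k\circ y)K\in\cK.
$$
By \eqref{law} and the chain rule, the first two covariant derivatives of
$y^{*}\hat k$ are almost everywhere the pull-backs of those of $\hat k$.
Changing variables, we get $I(\hat g,\hat k)=I(\bar g,e^{2f}k)$, which proves
the last assertion. \qed

\section{Regularity of critical metrics}

Here is the main result of the article.

\begin{theorem}\label{main}
Let $\tau\in\bR$ and let $g$ be an admissible $\tau$-critical metric on $M$.
Then there exist a real analytic manifold $\hat M$, a smooth $\tau$-critical
metric $\hat g$ on $\hat M$, a homeomorphism $\Phi:M\to\hat M$ of class
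$W^{3}_{2-}$, and $f\in W^{2}_{2,\loc}(M)$ such that
$$
e^{2f}g=\Phi^{*}\hat g\quad\text{(a.e.)}.
$$
In local coordinates $e^{-f}D\Phi$ and its inverse belong to
$W^{2}_{2,\loc}\cap L_{\infty,\loc}$. Moreover,

(i) if $\tau\ne-1/3$, then $f=0$ and $\hat g$ is analytic;

(ii) if $\tau=-1/3$, then $\hat g$ is locally conformal to analytic
scalar-flat metrics;

(iii) if $M$ is compact, then $\hat M$ is diffeomorphic to $M$.
\end{theorem}

Proof. \emph{Step 1. Local analyticity.} Near an arbitrary point choose $f$ as
in Theorem \ref{curvature}. Then Assumption \ref{ass Rm} and \eqref{EL} hold.
Theorem \ref{coordinates} and Lemma \ref{transfer} produce harmonic coordinates
in which $e^{2f}g$ is a $\tau$-critical metric $\hat g\in W^{2}_{\infty-}$. In
this step curvatures and covariant derivatives refer to $\hat g$. Either $R=0$
or $1+3\tau\ne0$. Hence \eqref{trace} and the equality $I(\hat g,\cdot)=0$
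give, in the sense of distributions,
\begin{equation}\label{final}
\Delta R=0,\qquad\Delta\Ric=(1+2\tau)\nabla^{2}R+P.
\end{equation}

Suppose that $\hat g\in W^{m}_{\infty-}$ for some $m\geq2$. We use the
following classical fact: if $w\in W^{m-2}_{\infty-}$ and
$D_{k}(\hat g^{kl}D_{l}w)\in W^{m-3}_{\infty-}$, then
$w\in W^{m-1}_{\infty-}$. (For $m=2$ the coefficients are $C^{1}$, and one
applies the interior $W^{1}_{p}$-estimate to the mollifications of $w$, using
Friedrichs' commutator lemma.) For a tensor $w\in W^{m-2}_{\infty-}$ the
difference $\Delta w-D_{k}(\hat g^{kl}D_{l}w)$ lies in $W^{m-3}_{\infty-}$,
and $P\in W^{m-2}_{\infty-}$. So \eqref{final} shows first that
$R\in W^{m-1}_{\infty-}$ and then that $\Ric\in W^{m-1}_{\infty-}$. By
\eqref{ricci}, $\hat g\in W^{m+1}_{\infty-}$. Thus $\hat g$ is smooth.

Now view \eqref{ricci} and \eqref{final} as a system for
$(\hat g,R,\Ric)$. Give the unknowns the weights $3,2,2$ and the equations the
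weights $-1,0,0$. The principal symbol in the sense of Douglis and Nirenberg
is triangular, with $\hat g^{kl}\xi_{k}\xi_{l}$ on the diagonal. Smooth
solutions of analytic systems which are elliptic in this sense are analytic
\cite{Mo}. Hence $\hat g$ is analytic.

\emph{Step 2. The new atlas.} Step 1 provides a covering of $M$ by charts
$y_{\alpha}$ and functions $f_{\alpha}$ such that $g_{\alpha}=e^{2f_{\alpha}}g$
is analytic in the coordinates $y_{\alpha}$. On the overlap of two charts put
$h=e^{f_{\beta}-f_{\alpha}}\in W^{2}_{2-}$. If $\tau\ne-1/3$, then $h=1$.
Otherwise $g_{\alpha}$ and $g_{\beta}=h^{2}g_{\alpha}$ are both scalar-flat,
which means that $h$ is $g_{\alpha}$-harmonic. Therefore $h$ is analytic in the
coordinates $y_{\alpha}$, and it is strictly positive by the maximum principle.

In both cases $g_{\beta}$ is an analytic metric in the coordinates
$y_{\alpha}$. The components of $y_{\beta}\circ y_{\alpha}^{-1}$ are weakly
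harmonic for it, and so they are analytic. Thus the $y_{\alpha}$ form an
analytic atlas. Let $\hat M$ be $M$ with this atlas and let $\Phi$ be the
identity map.

Take a subordinate partition of unity $\psi_{\alpha}$, smooth on $\hat M$, and
set $f=\sum\psi_{\alpha}f_{\alpha}$. Each $f-f_{\alpha}$ is smooth on its
domain in $\hat M$, and hence is of class $W^{2}_{4-}$ on $M$. Consequently
$f\in W^{2}_{2,\loc}(M)$, and $e^{2f}g$ is a smooth $\tau$-critical metric on
$\hat M$. The assertions about $\Phi$ follow from \eqref{Dy}. Only (iii)
remains to be proved.

\emph{Step 3. The smooth structure.} Let $M$ be compact. Embed $\hat M$
smoothly into some $\bR^{n}$ and let $\pi$ be the nearest point projection onto
$\hat M$. Using a smooth metric on $M$ and a smooth radial probability density
$\eta$ with compact support, define the smooth maps
$$
\Phi_{\varepsilon}(x)=\int_{T_{x}M}\Phi(\exp_{x}\varepsilon v)\eta(v)\,dv.
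$$
They converge uniformly to $\Phi$ as $\varepsilon\downarrow0$.

In a chart $D\Phi=e^{f}K$, where now $K\in W^{1}_{4}\cap L_{\infty}$ is an
$n\times4$ matrix. Its columns are tangent to $\hat M$ at $\Phi(x)$, and
$|K\xi|\geq\nu|\xi|$ for some $\nu>0$. The matrix $D\Phi_{\varepsilon}(x)$ is an
average of $e^{f}(K+O(\varepsilon))$ over a ball $B=B_{N\varepsilon}(x)$, with
a density bounded by $N/|B|$. By the Poincar\'e and Trudinger inequalities,
$$
\big(|e^{f-(f)_{B}}-1|+|K-(K)_{B}|\big)_{B}\to0
$$
as $\varepsilon\downarrow0$, locally uniformly in $x$. Hence, for a suitable
$x'\in B$ at which the above properties of $K$ hold,
$$
e^{-(f)_{B}}D\Phi_{\varepsilon}(x)=K(x')+o(1).
$$
Since $D\pi(\Phi(x'))K(x')=K(x')$ and $\Phi_{\varepsilon}(x)-\Phi(x')=o(1)$,
the same relation holds for $\pi\circ\Phi_{\varepsilon}$ in place of
$\Phi_{\varepsilon}$. So, for small $\varepsilon$, the map
$\pi\circ\Phi_{\varepsilon}:M\to\hat M$ is a local diffeomorphism and thus a
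covering. It is homotopic to the homeomorphism $\Phi$, and therefore has one
sheet. \qed

\begin{corollary}
Let $g$ be admissible.

(i) If $M$ is oriented and $W^{+}=0$ (a.e.) or $W^{-}=0$ (a.e.), then the
conclusion of Theorem \ref{main} holds with $\tau=-1/3$.

(ii) If \eqref{critical} holds for all $k$ supported away from a closed
discrete set, then the conclusion of Theorem \ref{main} holds on all of $M$.
\end{corollary}

Proof. (i) The integrals of $|W|^{2}$ and $2|W^{\pm}|^{2}$ differ by a multiple
of the Pontryagin integral, so $g$ is Bach-flat.

(ii) In a chart centered at an exceptional point take
$\chi_{n}(x)=\chi(n^{-1}\ln(1/|x|))$, where $\chi$ is smooth, $\chi=0$ on
$(-\infty,1]$, and $\chi=1$ on $[2,\infty)$. Then $\chi_{n}\to0$ boundedly,
almost everywhere, and in $W^{2}_{2}$. For smooth $k$ supported near this
point, \eqref{form} gives $I(g,k)=I(g,\chi_{n}k)\to0$. Hence $g$ is
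$\tau$-critical on $M$. \qed

\begin{remark}
The argument of Step 2 also shows that $\Phi$ is unique up to a smooth
diffeomorphism, and that $f$ is unique up to a function which is smooth on
$\hat M$. Hence the following examples near the origin of $\bR^{4}$ show that
one cannot require $\Phi\in C^{1}$ or $f\in L_{\infty,\loc}$, even for
continuous $g$. Let $\ell=\ln(1/|x|)$.

If $\Phi(x)$ is obtained from $x$ by rotation through the angle $\ln\ell$ in
the $(x^{1},x^{2})$-plane, then $g=(D\Phi)^{*}D\Phi$ is admissible, continuous,
and flat, but $\Phi$ is not differentiable at the origin.

If $\Phi(x)=\ell x$, then $g=\ell^{-2}(D\Phi)^{*}D\Phi$ is admissible,
continuous, and conformally flat, but $f=\ln\ell$ is unbounded.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACR} R. Avalos, A. Cogo, and A. Royo Abrego,
\emph{Bach-flat metrics and global regularity of conformal structures},
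arXiv:2610.35257 (2026).

\bibitem{Be} A.L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{BB} J. Bourgain and H. Brezis,
\emph{New estimates for elliptic equations and Hodge type systems},
J. Eur. Math. Soc. 9 (2007), 277--315.

\bibitem{CFL} F. Chiarenza, M. Frasca, and P. Longo,
\emph{$W^{2,p}$-solvability of the Dirichlet problem for nondivergence elliptic
equations with VMO coefficients}, Trans. Amer. Math. Soc. 336 (1993), 841--853.

\bibitem{DK} D. DeTurck and J. Kazdan,
\emph{Some regularity theorems in Riemannian geometry},
Ann. Sci. \'Ecole Norm. Sup. (4) 14 (1981), 249--260.

\bibitem{Gi} M. Giaquinta,
\emph{Multiple integrals in the calculus of variations and nonlinear elliptic
systems}, Princeton University Press, Princeton, 1983.

\bibitem{Kr} N.V. Krylov,
\emph{Elliptic equations with VMO $a$, $b\in L_{d}$, and $c\in L_{d/2}$},
Trans. Amer. Math. Soc. 374 (2021), 2805--2822. Statements are numbered as in
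the arXiv version of April 2020.

\bibitem{LS} T. Liimatainen and M. Salo,
\emph{Local gauge conditions for ellipticity in conformal geometry},
Int. Math. Res. Not. IMRN (2016), 4058--4077.

\bibitem{MR} D. Martino and T. Rivi\`ere,
\emph{Construction of harmonic coordinates for weak immersions},
arXiv preprint (2025).

\bibitem{Ma} V. Maz'ya,
\emph{Estimates for differential operators of vector analysis involving
$L^{1}$-norm}, J. Eur. Math. Soc. 12 (2010), 221--240.

\bibitem{Mo} C.B. Morrey, Jr.,
\emph{On the analyticity of the solutions of analytic non-linear elliptic
systems of partial differential equations. I},
Amer. J. Math. 80 (1958), 198--218.

\bibitem{Rc} S. Rickman, \emph{Quasiregular mappings}, Springer, Berlin, 1993.

\bibitem{Ri} T. Rivi\`ere, \emph{Analysis aspects of Willmore surfaces},
Invent. Math. 174 (2008), 1--45.

\bibitem{St} J. Streets,
\emph{Asymptotic curvature decay and removal of singularities of Bach-flat
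metrics}, Trans. Amer. Math. Soc. 362 (2010), 1301--1324.

\bibitem{TV1} G. Tian and J. Viaclovsky,
\emph{Bach-flat asymptotically locally Euclidean metrics},
Invent. Math. 160 (2005), 357--415.

\bibitem{TV2} G. Tian and J. Viaclovsky,
\emph{Moduli spaces of critical Riemannian metrics in dimension four},
Adv. Math. 196 (2005), 346--372.

\bibitem{Uh} K. Uhlenbeck, \emph{Connections with $L^{p}$ bounds on curvature},
Comm. Math. Phys. 83 (1982), 31--42.

\end{thebibliography}

\end{document}
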